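\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsthm,amsmath,enumerate,hyperref}

\newcommand{\K}{\Bbbk}
\newcommand{\E}{\mathbb E}
\newcommand{\LL}{\mathbb L}
\newcommand{\cP}{\mathcal P}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\trdeg}{trdeg}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exm}[thm]{Example}

\begin{document}

\title{A rank bound for sums of products of polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 13P99, 68Q25; Secondary 13A30, 13D02, 14N20}
\keywords{Products of forms, syzygies, Orlik-Terao algebra, depth four circuit, identity testing.}

\begin{abstract}
\noindent It is shown that, in characteristic zero, if $k$ coprime products of polynomials of degree at most $\delta$ add up to zero and no proper subsum vanishes, then their factors have transcendence degree at most $k^{10k^2}\delta^{4k}$. The existence of a bound depending only on $k$ and $\delta$ was conjectured by Beecken, Mittmann and Saxena. The proof turns the reciprocals of the factors into syzygies of the products. It follows that depth four circuits of bounded top and bottom fan-in have a deterministic polynomial time black-box identity test.
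\end{abstract}
\maketitle

\section*{Introduction}

This paper is about linear relations among products of polynomials of small degree. Suppose that
\[
T_1+\cdots+T_k=0,
\]
where the $T_i$ are nonzero polynomials over a field of characteristic zero, and that all their irreducible factors have degree at most $\delta$. Assume that the $T_i$ have no common factor and that no proper subsum vanishes. The \emph{rank} of this identity is the transcendence degree of the set of factors. There is no restriction on the number of factors or of variables.

Beecken, Mittmann and Saxena \cite{BMS} conjectured that the rank is bounded in terms of $k$ and $\delta$ alone, and even by a polynomial in $k$ and $\delta$. They proved that any bound in terms of $k$ and $\delta$ yields a deterministic polynomial time identity test for depth four arithmetic circuits with top fan-in $k$ and bottom fan-in $\delta$. The problem has been approached mostly through Sylvester-Gallai theorems. These settle the case of linear factors \cite{KS,SS} and the case of three summands \cite{PeSh,GOS}. We know of no earlier bound that is valid for all $k$ and $\delta$.

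Our argument has some resemblance to the work of Garrousian, Simis and Toh\u aneanu \cite{GST}. They identify the algebra generated by the reciprocals of some linear forms with the special fiber of an ideal generated by products of those forms. They then study the rational map defined by the products by means of its Hilbert-Burch syzygies. Reciprocals and products also appear in our study of the map
\[
\Phi: x\mapsto (T_1(x):\cdots:T_k(x)).
\]
On a line every polynomial is a product of linear forms. If the line has high contact with a fiber of $\Phi$, then the power sums of the reciprocals of the roots form syzygies of the $T_i$. Since the factors have small degree, these syzygies have no denominators. For suitable lines their degree is below what the Hilbert-Burch matrix allows, so they vanish. This produces a large family of lines in the fibers of $\Phi$, and such a family bounds the rank.

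Our first result is that for three summands the rank is at most $1080\,\delta^2$ (see Theorem \ref{three}). The main result is that in general it is at most $k^{10k^2}\delta^{4k}$ (see Theorem \ref{main}). The identity test follows (see Corollary \ref{pit}). Thus we prove the conjectured boundedness, with polynomial dependence on $\delta$ for every fixed $k$. We do not obtain polynomial dependence on $k$, and for $\delta=1$ the known bounds are better than ours.

\smallskip

The paper is arranged in four sections. The first gathers facts about fields of constants and about syzygies on a generic line. The second reviews the literature and explains the role of the reciprocals. The third constructs the lines in the fibers, assuming that there are no unexpected syzygies of low degree. The last removes this assumption and proves the main theorems.

\section{Field theoretic notions and syzygies}\label{prelim}

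Unless stated otherwise, $\K$ is an algebraically closed field of characteristic zero, $R:=\K[X_1,\ldots,X_N]$, and $K$ is the fraction field of $R$. A \emph{prime} is an irreducible polynomial, taken up to a scalar. Polynomials are \emph{coprime} if no prime divides all of them. The degree of a vector of polynomials is the largest degree of an entry.

We use three standard facts about fields $\E\subset\LL$ of characteristic zero.
\begin{enumerate}
\item[(D1)] For $y\in\LL^N$, the vectors $Dy$, with $D$ an $\E$-derivation of $\LL$, form an $\LL$-subspace of dimension $\trdeg_\E\E(y)$.
\item[(D2)] The transcendence degree over $\K$ of a subset of $K$ is the dimension of the $K$-span of its gradients.
\item[(D3)] If a subspace of $\LL^r$ is stable under a derivation $D$, then $D$ kills the entries of its reduced echelon basis. Indeed, $D$ sends a basis vector to a vector of the subspace whose pivot entries are zero.
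\end{enumerate}

\subsection{Fields of constants.}

For a finite set $G\subset R$, let $F_G$ be the algebraic closure of $\K(G)$ in $K$. Call a prime $f$ \emph{$G$-vertical} if it divides a nonzero element of $\K[G]$, and \emph{$G$-horizontal} otherwise. If $f$ is $G$-horizontal, then the valuation $\ord_f$ is trivial on $\K(G)$, hence on $F_G$.

\begin{lem}\label{divide}
Let $b_1,\ldots,b_r\in F_G^\times$ and let $V_1,\ldots,V_r$ be coprime products of $G$-horizontal primes. If a nonzero vector $(W_i)\in R^r$ is proportional over $K$ to $(b_iV_i)$, then $V_i$ divides $W_i$ for every $i$.
\end{lem}
\begin{proof}
Write $W_i=\lambda b_iV_i$. Given a $G$-horizontal prime $f$, choose $j$ with $f\nmid V_j$. Then $\ord_f\lambda=\ord_fW_j\geq0$, so $\ord_fW_i\geq\ord_fV_i$.
\end{proof}

Let $\cP$ be a finite set of primes of degree at most $\delta$. A subset $G\subset\cP$ is \emph{closed} if every $G$-vertical member of $\cP$ lies in $F_G$. The empty set is closed.

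\begin{lem}\label{closure}
For each $G\subset\cP$ there is a closed set $G^+\subset\cP$ with $F_G\subset F_{G^+}$ and $|G^+|\leq\delta|G|$.
\end{lem}
\begin{proof}
The conditions $g(X+tv)=g(X)$ for $g\in G$, read as identities in $t$, amount to at most $\delta|G|$ equations over $K$ in the unknown vector $v$. They hold for $v=0$. By Krull's theorem they have a solution $v$, in an extension of $K$, with $\trdeg_KK(v)\geq N-\delta|G|$. Put
\[
\mathcal B:=\{h\in R\mid h(X+tv)=h(X)\}.
\]
This is a subalgebra containing $G$. Comparing degrees in $t$ shows that it contains every factor of each of its nonzero elements. For $h\in\mathcal B$ the vector $v$ satisfies the $K$-linear equation $\nabla h\cdot v=0$. Hence $\trdeg\mathcal B\leq\delta|G|$ by (D2).

Let $G^+$ be a maximal algebraically independent subset of $\cP\cap\mathcal B$. Then $G\subset\cP\cap\mathcal B\subset F_{G^+}$. A $G^+$-vertical member of $\cP$ divides a nonzero element of $\mathcal B$. So it lies in $\mathcal B$, and hence in $F_{G^+}$.
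\end{proof}

The next lemma is a form of the familiar Wronskian argument for vanishing sums (compare \cite{BrMa}).

\begin{lem}\label{wronskian}
Let $G$ consist of at most $m$ polynomials of degree at most $\delta$. Let $V_1,\ldots,V_r$, with $2\leq r\leq k$, be nonzero polynomials of degree at most $d$ that have exactly one $F_G$-linear relation up to a scalar. Then this relation is proportional over $K$ to a nonzero vector in $R^r$ of degree at most $k(d+km\delta)$.
\end{lem}
\begin{proof}
We may assume that $G=\{g_1,\ldots,g_m\}$ is algebraically independent. Consider the derivations that send $h$ to the various $(m+1)$-minors of the Jacobian matrix of $g_1,\ldots,g_m,h$. They preserve $R$ and raise degrees by at most $m\delta$. By (D2) their common kernel in $K$ is $F_G$.

Let $E_l\subset K^r$ be spanned by the images of $(V_1,\ldots,V_r)$ under all products of at most $l$ of these derivations. Once $E_l=E_{l+1}$, the space $E_l$ is stable under them, so it is defined over $F_G$ by (D3). Its annihilator is then spanned by $F_G$-relations among the $V_i$. Conversely, every such relation annihilates every $E_l$. Thus the chain increases strictly until it reaches dimension $r-1$, which happens for some $l\leq r-2$. The relation is therefore given by the maximal minors of an $(r-1)\times r$ matrix with entries of degree at most $d+km\delta$.
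\end{proof}

\subsection{Syzygies on a generic line.}\label{line}

Let $p,p'$ be two vectors of $N$ indeterminates, let $s$ be one more indeterminate, and put
\[
\K_0:=\K(p,p'),\qquad x:=p+sp'.
\]
The coordinates of $x$ are algebraically independent over $\K$. If $f$ is a prime, then $f(x)$ is irreducible in $\K[p,p',s]$ and has degree $\deg f$ in $s$. So it is irreducible in $\K_0[s]$, and its roots are simple. Distinct primes give polynomials without a common root.

A \emph{syzygy} of $h_1,\ldots,h_r\in K^\times$ will mean a vector $\sigma\in\K_0[s]^r$ with $\sum_i\sigma_ih_i(x)=0$. Its degree is the degree in $s$. Let $(W_i)$ be a vector of coprime polynomials proportional to $(h_i)$. Homogenize the $W_i(x)$ and apply the Hilbert-Burch theorem \cite[Theorem 20.15]{Ei}. This gives a basis of the module of syzygies whose degrees $e_1\leq\cdots\leq e_{r-1}$ satisfy
\begin{equation}\label{HB}
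e_1+\cdots+e_{r-1}=\max_i\deg W_i.
\end{equation}
Moreover, a syzygy of degree $e$ is a combination of the basis vectors of degree at most $e$. We call the $e_j$ the \emph{syzygy degrees} of $(h_i)$.

A gap in these degrees gives relations that hold globally. This is the argument of Grauert and M\"ulich (see \cite[Chapter II, \S2]{OSS}), which we include in the form needed.

\begin{lem}\label{gap}
Let $\theta\geq0$ and assume that no syzygy degree lies in $(\theta,\theta+1]$. Let $S\subset\K_0(s)^r$ be the span of the syzygies of degree at most $\theta$. Then $S$ has a basis consisting of vectors $\sigma(x)$, where $\sigma\in R^r$ has degree at most $r\theta$ and $\sum_i\sigma_ih_i=0$. The basis can be chosen so that any vector of $S$ supported within the support of a basis vector is a multiple of that basis vector.
\end{lem}
\begin{proof}
The derivations
\[
\frac{\partial}{\partial p'_j}-s\frac{\partial}{\partial p_j}\quad(1\leq j\leq N),\qquad
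\frac{\partial}{\partial s}-\sum_jp'_j\frac{\partial}{\partial p_j}
\]
kill $x$. They preserve $\K_0[s]$ and raise degrees by at most one. So they send syzygies of degree at most $\theta$ to syzygies of degree at most $\theta+1$, which lie in $S$. In the coordinates $(x,p',s)$ they are the partial derivatives with respect to $p'$ and $s$. By (D3), the reduced echelon basis of $S$ has entries in $\K(x)$.

Write the Pl\"ucker coordinates of $S$ as $P_I(x)$, with coprime $P_I\in R$. The maximal minors of the Hilbert-Burch basis vectors of degree at most $\theta$ are polynomials in $s$ of degree at most $r\theta$, and they are proportional to the $P_I(x)$. Since the latter are coprime in $\K_0[s]$, we get $\deg P_I\leq r\theta$.

Multiply the reduced echelon basis by the Pl\"ucker coordinate of its pivot columns. The nonzero entries of the resulting vectors are of the form $\pm P_I(x)$. The last assertion holds for any reduced echelon basis.
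\end{proof}

\section{Sums of products}\label{sums}

\subsection{Identities and their rank.}

A \emph{$(k,\delta)$-identity} is an equation
\begin{equation}\label{identity}
T_1+\cdots+T_k=0
\end{equation}
in which the $T_i\in R$ are nonzero and coprime, their prime factors have degree at most $\delta$, and no proper nonempty subsum is zero. These are the simple and minimal identities of \cite{BMS}. We write $\cP$ for the set of primes dividing $T_1\cdots T_k$, and we call $\trdeg_\K\K(\cP)$ the \emph{rank}.

The conditions are preserved when the ground field is extended, and any factors of the $T_i$ lie in $\K[\cP]$. So a bound for the rank over algebraically closed fields applies over all fields of characteristic zero, whether or not the given factors are irreducible.

The following remark lists the earlier results known to us that are closest to ours.

\begin{rem}\leavevmode
\begin{enumerate}[i.]
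\item For $\delta=1$ the question goes back to Dvir and Shpilka \cite{DS}. Over the reals, Kayal and Saraf \cite{KS} gave a bound depending only on $k$. Saxena and Seshadhri \cite{SS} improved it to $O(k^2)$.
\item For $\delta=1$ and $k=3$, Pereira and Yuzvinsky \cite{PY} bound the rank by comparing the degree of the Jacobian of a Gauss map with its vanishing along the special fibers. Our degree count is inspired by theirs.
\item Gupta \cite{Gu} proposed to treat $\delta>1$ by nonlinear Sylvester-Gallai theorems. For $k=3$ this was carried out by Peleg and Shpilka \cite{PeSh} when $\delta=2$, and by Garg, Oliveira and Sengupta \cite{GOS} for all $\delta$.
\item Dutta, Dwivedi and Saxena \cite{DDS} gave a black-box identity test in quasipolynomial time for all fixed $k$ and $\delta$. Guo and Wang \cite{GW} gave one in polynomial time for $k=3$, in any characteristic, when one summand is squarefree.
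\end{enumerate}
\end{rem}

\begin{exm}
It is well known that no bound exists in positive characteristic. Let $P(Z)$ be the product of the forms $Z+\ell$, where $\ell$ runs through the span of $X_1,\ldots,X_n$ over the prime field. This polynomial is additive in $Z$. Hence $P(Y)+P(Z)-P(Y+Z)=0$, which is a $(3,1)$-identity of rank $n+2$.
\end{exm}

\subsection{The algebra of reciprocals.}

The rank is also the dimension of the algebra $\K[1/f\mid f\in\cP]$. If $\cP$ consists of $n$ linear forms, this is the Orlik-Terao algebra. By \cite[Theorem 2.4]{GST} it is the special fiber of the ideal of $(n-1)$-fold products, so the rank is the analytic spread of that ideal. The same proof applies to forms of any one degree.

Reciprocals give syzygies of products in the following way. Differentiating \eqref{identity} along a vector $w$ gives
\[
\sum_i\Big(\sum_{f\in\cP}\ord_f(T_i)\,\frac{\nabla f\cdot w}{f}\Big)T_i=0.
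\]
We will expand this relation along a line $x+tv$. For a linear form $\ell$ one has
\[
\frac{\ell(w)}{\ell(x+tv)}=\sum_{l\geq0}(-t)^l\,\frac{\ell(w)\ell(v)^l}{\ell(x)^{l+1}},
\]
so the coefficients of the expansion lie in the Orlik-Terao algebra. For general $f$, and $w=v$, they are, up to sign, the power sums of the reciprocals of the roots of $f(x+tv)$. There are at most $\delta$ such roots, and so the first $\delta$ power sums control all the others. This is the only use that the next section makes of the degrees of the prime factors.

\section{Reciprocals, syzygies and lines in the fibers}\label{core}

For the induction we must allow coefficients in a field $F_G$, as well as a few factors of large degree. Throughout this section we work with the following data:
\begin{itemize}
\item a set $G$ of $m$ polynomials of degree at most $\delta$;
\item coprime nonzero polynomials $U_1,\ldots,U_r$ of degree at most $d$, where $2\leq r\leq k$;
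\item elements $b_i\in F_G^\times$ with $\sum_ib_iU_i=0$;
\item a real number $e>0$ and an integer $q\geq1$ with $d\leq qe$.
\end{itemize}
Let $B$ be the product of the distinct primes of degree greater than $\delta$ that divide $U_1\cdots U_r$. We assume:
\begin{enumerate}
\item[(H1)] every syzygy of $(b_iU_i)$ of degree less than $e$ has all its entries equal;
\item[(H2)] $\deg B\leq e/3$.
\end{enumerate}
Condition (H1) is a statement about linear equations over $\K_0$, so it persists over any extension of $\K_0$.

Our goal is to bound the transcendence degree of the primes dividing $U_1\cdots U_r$. If $e<3\delta$, there are at most $kd<3kq\delta$ of them. So we assume that $e\geq3\delta$, and we set
\[
L:=8\delta(kq+m),\qquad c:=60kq\delta^2(kq+m),\qquad
\mu:=\Big\lfloor\frac{e}{3L}\Big\rfloor,\qquad \nu:=\Big\lceil\frac e3\Big\rceil-1.
\]
Then
\begin{equation}\label{numbers}
\delta\mu\leq L\mu\leq e/3<L(\mu+1),\qquad \mu\leq\nu<e/3\leq\nu+1,\qquad \delta\leq\nu+1.
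\end{equation}

\subsection{Directions of low degree.}

Keep the generic line $x=p+sp'$ of Subsection \ref{line}, and put $\varphi_i:=U_i/U_1$. We look for a direction $v=v_0+v_1s+\cdots+v_\mu s^\mu$ by counting equations, as in the proof of Tsen's theorem. Note that for $P\in R$, the coefficient of $t^l$ in $P(x+tv)$ has degree at most $\deg P+l\mu$ in $s$.

\begin{lem}\label{direction}
There are a field $\E\supset\K_0$, over which $s$ is transcendental, and a vector $v\in\E[s]^N$ of degree at most $\mu$ such that:
\begin{enumerate}
\item[{\rm (a)}] $g(x+tv)=g(x)$ for all $g\in G$;
\item[{\rm (b)}] $\varphi_i(x+tv)\equiv\varphi_i(x)\bmod t^{\delta+1}$ for all $i$;
\item[{\rm (c)}] the coordinates of $v$ have transcendence degree at least $N-c$ over $\K_0(s)$.
\end{enumerate}
\end{lem}
\begin{proof}
Regard the $N(\mu+1)$ coordinates of $v_0,\ldots,v_\mu$ as unknowns. Condition (a) asks for the vanishing of $m\delta$ polynomials in $s$. Each has at most $\delta+\delta\mu+1\leq2\delta(\mu+1)$ coefficients.

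Condition (b) asks for the vanishing of the coefficients of $t,\ldots,t^\delta$ in
\[
U_i(x+tv)U_1(x)-U_1(x+tv)U_i(x),\qquad 2\leq i\leq r.
\]
These are at most $k\delta$ polynomials in $s$. By \eqref{numbers}, each has at most
\[
2d+\delta\mu+1\leq(6qL+\delta)(\mu+1)\leq7qL(\mu+1)
\]
coefficients. In total there are at most $(7kq\delta L+2m\delta^2)(\mu+1)\leq c(\mu+1)$ equations over $\K_0$, and zero is a solution. Let $(v_0,\ldots,v_\mu)$ be the generic point of a component of the solution set, and let $\E$ be its function field. Krull's theorem gives $\trdeg_{\K_0}\E\geq(N-c)(\mu+1)$.

Take independent indeterminates $s_0,\ldots,s_\mu$ over $\E$. By interpolation, $\E(s_0,\ldots,s_\mu)$ is generated over $\K_0(s_0,\ldots,s_\mu)$ by the $\mu+1$ vectors $v(s_j)$. Each of them contributes at most the transcendence degree of $v$ over $\K_0(s)$. This gives (c).
\end{proof}

Fix such a $v$. Let $J\leq\infty$ be the largest value such that
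\[
\varphi_i(x+tv)\equiv\varphi_i(x)\bmod t^J\quad\text{for all }i.
\]
Thus $J>\delta$. Expand the logarithmic gradients along the line:
\[
\omega_i(t):=\frac{\nabla\varphi_i}{\varphi_i}(x+tv)
=\sum_f\ord_f(\varphi_i)\,\frac{\nabla f(x+tv)}{f(x+tv)}
=\sum_{l\geq0}\omega_{i,l}\,t^l,\qquad \omega_{i,l}\in\E(s)^N.
\]
The series $\omega_i(t)\cdot v$ is the logarithmic derivative of $\varphi_i(x+tv)$ with respect to $t$. Since the characteristic is zero, we have
\begin{equation}\label{contact}
\begin{gathered}
\omega_{i,l}\cdot v=0\ \text{ for all $i$ and all } l<J-1;\\
\text{if }J<\infty,\text{ then }\omega_{i,J-1}\cdot v\neq0\text{ for some }i.
\end{gathered}
\end{equation}

Call $w\in\E[s]^N$ \emph{admissible} if it has degree at most $\nu$ and
\[
\nabla g(x+tv)\cdot w=0\quad(g\in G),\qquad \omega_i(t)\cdot w\equiv0\bmod t^\delta\quad(1\leq i\leq r).
\]
The vector $v$ is admissible, by Lemma \ref{direction}(a) and \eqref{contact}.

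\begin{lem}\label{many}
The admissible vectors span a subspace of $\E(s)^N$ of codimension less than $L$.
\end{lem}
\begin{proof}
The first condition asks for the vanishing of $m\delta$ polynomials in $s$. Each has at most $\delta+\delta\mu+\nu\leq3(\nu+1)$ coefficients.

The second asks for the vanishing of the first $\delta$ coefficients in $t$ of
\[
(U_1\nabla U_i-U_i\nabla U_1)(x+tv)\cdot w,\qquad 2\leq i\leq r.
\]
These are at most $(k-1)\delta$ polynomials in $s$. Each has at most $2d+\delta\mu+\nu+1\leq8q(\nu+1)$ coefficients.

So the admissible vectors form an $\E$-space of dimension at least $(N-c')(\nu+1)$, where $c':=8(k-1)q\delta+3m\delta<L$. On the other hand, a subspace of $\E(s)^N$ of dimension $n$ projects injectively onto some $n$ coordinates. Hence it contains at most $n(\nu+1)$ polynomial vectors of degree at most $\nu$ that are independent over $\E$.
\end{proof}

\subsection{A lemma on denominators.}

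We now show that the sums of reciprocals $\omega_{i,l}\cdot w$ form syzygies of very low degree.

\begin{lem}\label{vanish}
If $w$ is admissible and $l<\min\{J,L\}$, then $\omega_{i,l}\cdot w=0$ for all $i$.
\end{lem}
\begin{proof}
\emph{They form a relation.} The element $b_i(x+tv)\in\E(s)(t)$ is algebraic over $\E(s)$, by Lemma \ref{direction}(a). So it equals $b_i(x)$. Also $\nabla b_i$ is a $K$-linear combination of the $\nabla g$ with $g\in G$, so $\nabla b_i(x+tv)\cdot w=0$. Take the gradient of $\sum_ib_i\varphi_i=0$, evaluate at $x+tv$ and pair with $w$. This gives
\[
\sum_ib_i(x)\,\varphi_i(x+tv)\,\big(\omega_i(t)\cdot w\big)=0.
\]
Reducing modulo $t^J$, we find
\begin{equation}\label{relation}
\sum_i(\omega_{i,l}\cdot w)\,b_i(x)U_i(x)=0\qquad(l<J).
\end{equation}

\emph{Their denominators divide $B(x)$.} As a function of $s$, the element $\omega_{i,l}\cdot w$ can have a finite pole only at a root of $f(x)$, for some prime $f$ dividing $U_1\cdots U_r$. Let $\mathcal O$ be the local ring of $\overline\E[s]$ at such a root. Then $f(x)$ is a uniformizer of $\mathcal O$, and $h(x+tv)$ is a unit of $\mathcal O[[t]]$ for every prime $h\neq f$.

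Since the $U_i$ are coprime, there is an index $j$ with $a:=\ord_f\varphi_j\neq0$. The congruence $\varphi_j(x+tv)\equiv\varphi_j(x)$ shows that $(f(x+tv)/f(x))^a$ is congruent modulo $t^J$ to an element of $1+t\mathcal O[[t]]$. Extracting an $a$-th root, we get
\[
f(x+tv)\equiv f(x)u(t)\bmod t^J,\qquad u(t)\in1+t\mathcal O[[t]].
\]
Put $\psi(t):=\nabla f(x+tv)\cdot w\in\mathcal O[t]$. For every $i$ we obtain
\begin{equation}\label{polar}
\omega_i(t)\cdot w\equiv\ord_f(\varphi_i)\,\frac{\psi(t)}{f(x)u(t)}+\eta_i(t)\bmod t^J,\qquad \eta_i(t)\in\mathcal O[[t]].
\end{equation}
Thus for $l<J$ the pole of $\omega_{i,l}\cdot w$ is at most simple.

Suppose that $\deg f\leq\delta$. For $i=j$ the left side of \eqref{polar} vanishes modulo $t^\delta$, and $\delta<J$. Hence the first $\delta$ coefficients of $\psi(t)/f(x)$ lie in $\mathcal O$. But $\psi$ has degree less than $\delta$ in $t$, so these are all of its coefficients. By \eqref{polar} there is no pole at all. We conclude that $B(x)\,(\omega_{i,l}\cdot w)\in\E[s]$ for $l<J$.

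\emph{They have low degree.} The degree of a rational function of $s$ is that of its numerator minus that of its denominator. The coefficient of $t^l$ in $f(x+tv)/f(x)$ has degree at most $l\mu$, so the same holds for the inverse series. The coefficient of $t^l$ in $\nabla f(x+tv)\cdot w/f(x)$ has degree at most $l\mu+\nu$. Therefore $\omega_{i,l}\cdot w$ has degree at most $l\mu+\nu$.

By \eqref{relation}, (H2) and \eqref{numbers}, the polynomials $B(x)\,(\omega_{i,l}\cdot w)$ form a syzygy of $(b_iU_i)$ of degree at most
\[
\deg B+L\mu+\nu<e.
\]
Its first entry is zero, since $\varphi_1=1$. By (H1) the syzygy is zero.
\end{proof}

\subsection{Lines in the fibers.}

It is classical that, at a general point, a line with sufficiently high contact with a variety lies in that variety (see \cite{La}). We need a version in which the required order of contact does not depend on $N$.

Let $\LL$ be an algebraic closure of $\E(s)$. By (D1) there are $\K$-derivations $D_1,\ldots,D_N$ of $\LL$ such that $D_jx$ is the $j$-th standard basis vector $\varepsilon_j$. Define a linear operator $\Theta$ on $\LL^N$ by
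\[
(\Theta\xi)_j:=-\xi\cdot D_jv.
\]

\begin{lem}\label{contained}
One has $J=\infty$. That is, the polynomial $U_i(x+tv)/U_i(x)$ does not depend on $i$.
\end{lem}
\begin{proof}
If $J\leq L$, then Lemma \ref{vanish} with $w=v$ and $l=J-1$ contradicts \eqref{contact}. So $J>L$.

Apply $D_j$ coefficientwise to the congruence $\varphi_i(x+tv)/\varphi_i(x)\equiv1\bmod t^J$. This gives
\[
\omega_i(t)\cdot(\varepsilon_j+tD_jv)\equiv\omega_{i,0}\cdot\varepsilon_j\bmod t^J.
\]
Comparing coefficients, we find
\begin{equation}\label{krylov}
\omega_{i,l}=\Theta^l\omega_{i,0}\qquad(0\leq l<J).
\end{equation}

Let $\Omega_n\subset\LL^N$ be the span of the vectors $\Theta^l\omega_{i,0}$ with $l<n$. By \eqref{krylov} and Lemma \ref{vanish}, the space $\Omega_L$ is orthogonal to every admissible vector. By Lemma \ref{many}, $\dim\Omega_L<L$. So $\Omega_n=\Omega_{n+1}$ for some $n<L$, and it follows that $\Omega_L$ is stable under $\Theta$.

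If $J$ were finite, then each $\omega_{i,J-1}=\Theta^{J-1}\omega_{i,0}$ would lie in $\Omega_L$. It would then be orthogonal to the admissible vector $v$, contrary to \eqref{contact}.
\end{proof}

\begin{prop}\label{key}
Under {\rm (H1)} and {\rm (H2)}, the primes dividing $U_1\cdots U_r$ have transcendence degree at most $120kq\delta^2(kq+m)$ over $\K$.
\end{prop}
\begin{proof}
The case $e<3\delta$ was settled above. Otherwise we must show that the transcendence degree is at most $2c$. Let $\mathcal T\subset\LL^N$ be the space of the vectors $Dv$, where $D$ is a $\K_0(s)$-derivation of $\LL$. Such a derivation kills $x$. By (D1) and Lemma \ref{direction}(c), $\dim\mathcal T\geq N-c$.

By Lemma \ref{contained}, the polynomials $U_i(x+tv)$ all have the same roots in $\LL$. Call the distinct roots $\tau_1,\ldots,\tau_M$. They are nonzero.

\smallskip
{\sc Claim.} $M\leq c$.

Let $\tau$ be one of the roots and put $y:=x+\tau v$. Some prime $f$ vanishes at $y$. Some $U_i$ is not divisible by $f$, and $U_i(y)=0$, so a second prime vanishes at $y$. Hence $\trdeg_\K\K(y)\leq N-2$. By (D1) there is a nonzero $\xi\in\LL^N$ that is orthogonal to $v$ and to $Dy$ for every $\K$-derivation $D$ of $\LL$. Since $Dy=Dx+\tau Dv+(D\tau)v$, we get
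\[
\xi\cdot(Dx+\tau Dv)=0\quad\text{for all }D.
\]
Taking $D$ to be a $\K_0(s)$-derivation shows that $\xi\in\mathcal T^\perp$. Taking $D=D_j$ shows that $\Theta\xi=\tau^{-1}\xi$. Eigenvectors with distinct eigenvalues are independent. So $M\leq\dim\mathcal T^\perp\leq c$, as claimed.

\smallskip
Now let $f$ be any prime dividing $U_1\cdots U_r$. We have $f(x+tv)=f(x)\prod_a(1-t/\tau_a)^{n_a}$ for some integers $n_a\geq0$. The coefficient of $t$ gives
\[
\nabla f(x)\cdot v=-f(x)\sum_{a=1}^M\frac{n_a}{\tau_a}.
\]
If $D$ is a $\K_0(s)$-derivation that kills $\tau_1,\ldots,\tau_M$, it follows that $\nabla f(x)\cdot Dv=0$. The vectors $Dv$ obtained in this way form a subspace of $\mathcal T$ of codimension at most $M$, and this subspace does not depend on $f$. So the gradients $\nabla f(x)$ span a space of dimension at most $c+M\leq2c$. The result follows from (D2).
\end{proof}

\section{The main theorems}

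We return to a $(k,\delta)$-identity \eqref{identity}, with set of prime factors $\cP$.

\subsection{The case of three summands.}

Here the Hilbert-Burch matrix has only one column besides the given relation, and Proposition \ref{key} applies directly.

\begin{thm}\label{three}
The rank of a $(3,\delta)$-identity is at most $1080\,\delta^2$.
\end{thm}
\begin{proof}
Let $d:=\max_i\deg T_i$. We may assume that $d>0$. The vector $(1,1,1)$ is a syzygy, so by \eqref{HB} the syzygy degrees are $0$ and $d$. Thus (H1) holds for $U_i=T_i$, $b_i=1$ and $e=d$. Condition (H2) holds because $B=1$. Apply Proposition \ref{key} with $k=3$, $q=1$ and $G=\emptyset$.
\end{proof}

\subsection{The rank bound.}

For $k>3$ there may be further syzygies of low degree. We use them to split the identity into shorter ones, to which Proposition \ref{key} applies. This accounts for all the factors except for a part of small degree. Once the factors accounted for are treated as constants, a new linear relation must appear among the $T_i$.

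\begin{prop}\label{step}
Let $G\subset\cP$ be closed, with $m$ elements. Suppose that some $r\geq3$ of the $T_i$ form a minimally dependent family over $F_G$. Then there is a closed set $G^+\subset\cP$ such that $F_G\subset F_{G^+}$,
\[
|G^+|+1\leq k^{10k}\delta^4(m+1),
\]
and the span of $T_1,\ldots,T_k$ has smaller dimension over $F_{G^+}$ than over $F_G$.
\end{prop}
\begin{proof}
Say the family is $T_1,\ldots,T_r$. Put
\[
A:=4k^3,\qquad Q:=A^{k-2},\qquad m_1:=121kQ^2\delta^2(m+1).
\]
It suffices to find a set $G''$ with $G\subset G''\subset\cP$ and $|G''|\leq3k^3\delta m_1$, such that $T_1,\ldots,T_r$ have two independent relations over $F_{G''}$. Indeed, $T_1,\ldots,T_{r-1}$ extend to an $F_G$-basis of the span, and this basis becomes dependent over $F_{G''}$. Lemma \ref{closure} then gives a closed set $G^+$ with
\[
|G^+|\leq363k^4Q^2\delta^4(m+1)<k^{10k}\delta^4(m+1),
\]
where we used $k\geq3$ and $Q\leq k^{5k-10}$.

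Remove from $T_1,\ldots,T_r$ the prime factors that lie in $F_G$, and then divide by the greatest common divisor. This leaves coprime polynomials $V_1,\ldots,V_r$. They are products of $G$-horizontal members of $\cP$, because $G$ is closed. They are minimally dependent over $F_G$, say
\begin{equation}\label{circuit}
b_1V_1+\cdots+b_rV_r=0,\qquad b_i\in F_G^\times.
\end{equation}
Let $d:=\max_i\deg V_i$. Then $d>0$, since $r\geq3$.

The $V_i$ have at most $kd$ prime factors. If we adjoin all of these to $G$, then $T_1,\ldots,T_r$ become proportional, and so they acquire two independent relations. We refer to this as the \emph{trivial choice} of $G''$.

\smallskip
{\bf Step 1: a gap.} Let $e_1\leq\cdots\leq e_{r-1}$ be the syzygy degrees of $(b_iV_i)$. We have $e_1=0$ by \eqref{circuit}. By \eqref{HB} and Lemma \ref{divide}, we have $e_{r-1}\geq d/k$. At most $k-3$ degrees remain. So one of the $k-2$ disjoint open intervals
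\[
\Big(\frac{d}{kA^{j+1}},\frac{d}{kA^j}\Big),\qquad 0\leq j\leq k-3,
\]
contains no syzygy degree. Write it as $(\theta,A\theta)$, so that
\[
\frac{d}{kQ}\leq\theta\leq\frac{d}{kA}.
\]
If $\theta<1$, then $m+kd\leq m+k^2Q\leq m_1$, and the trivial choice works. So assume that $\theta\geq1$. Then $\theta+1<A\theta$, and Lemma \ref{gap} applies.

Let $S$ be the space in that lemma. It contains every syzygy of degree less than $A\theta$. Let $\Sigma\subset R^r$ be the set of vectors giving the basis of $S$ provided by the lemma. There are fewer than $k$ of them, and each has degree at most $k\theta$.

The supports of the members of $\Sigma$ cover $\{1,\ldots,r\}$, because $(1,\ldots,1)\in S$. They also connect this set. Otherwise the restriction of $(1,\ldots,1)$ to a connected component would lie in $S$, and a proper subsum of \eqref{circuit} would vanish.

\smallskip
{\bf Step 2: the shorter identities.} Let $\sigma\in\Sigma$ have support $I$. For $i\in I$, let $U_i$ be the quotient of $\sigma_iV_i$ by the greatest common divisor of these products. Then
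\[
\sum_{i\in I}b_iU_i=0,\qquad \deg U_i\leq d+k\theta\leq2d.
\]
We check the hypotheses of Section \ref{core} with $e:=(A-k)\theta$.

Let $(\rho_i)_{i\in I}$ be a syzygy of $(b_iU_i)$ of degree less than $e$. Then $(\rho_i\sigma_i(x))$, extended by zero, is a syzygy of $(b_iV_i)$ of degree less than $A\theta$. So it lies in $S$. It is supported in $I$, hence it is a multiple of $\sigma(x)$. Thus the $\rho_i$ are all equal, which is (H1).

Any prime of degree greater than $\delta$ that divides some $U_i$ divides $\prod_{i\in I}\sigma_i$. So $\deg B\leq k^2\theta\leq e/3$, which is (H2).

Finally $e\geq A\theta/2\geq d/(2kA^{k-3})$. So $2d\leq qe$ for $q:=4kA^{k-3}$, and $kq\leq Q$.

By Proposition \ref{key}, the primes dividing the $U_i$ have transcendence degree at most $120Q^2\delta^2(m+1)$. For each $\sigma\in\Sigma$, adjoin to $G$ a maximal algebraically independent subset of those among these primes that belong to $\cP$. This gives a set $G'\subset\cP$ with $|G'|\leq m_1$.

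\smallskip
{\bf Step 3: the remaining factors.} Write $V_i=C_iV_i'$, where $C_i$ is the product of the prime factors of $V_i$ that lie in $F_{G'}$, with their multiplicities.

Let $f\in\cP$ be a prime that is not in $F_{G'}$, and let $\sigma\in\Sigma$ have support $I$. Then $f$ divides none of the corresponding $U_i$. So $\ord_f(\sigma_iV_i)$ is the same for all $i\in I$, and
\[
|\ord_fV_i-\ord_fV_j|\leq\sum_{l\in I}\ord_f\sigma_l\qquad(i,j\in I).
\]
The supports connect $\{1,\ldots,r\}$, and $\ord_fV_j=0$ for some $j$. It follows that each $V_i'$ divides the product of all the nonzero entries of all the members of $\Sigma$. Hence
\[
d':=\max_i\deg V_i'\leq k^3\theta\leq\frac{d}{4k}.
\]

\smallskip
{\bf Step 4: a new relation.} If $T_1,\ldots,T_r$ have two independent relations over $F_{G'}$, take $G'':=G'$.

Otherwise $(b_iC_i)$ is, up to a scalar, the only $F_{G'}$-relation among the $V_i'$. By Lemma \ref{wronskian} it is proportional to a nonzero vector $(W_i)\in R^r$ of degree at most $k(d'+km_1\delta)$. The $C_i$ are coprime products of $G$-horizontal primes, so $C_i$ divides $W_i$ by Lemma \ref{divide}. Therefore
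\[
d\leq d'+\max_i\deg C_i\leq(k+1)d'+k^2m_1\delta\leq\frac d2+k^2m_1\delta.
\]
Thus $d\leq2k^2\delta m_1$. The trivial choice now has at most $m+kd\leq3k^3\delta m_1$ elements, as required.
\end{proof}

\begin{thm}\label{main}
Let $k\geq3$. Over a field of characteristic zero, the rank of a $(k,\delta)$-identity is less than
\[
\big(k^{10k}\delta^4\big)^{k-2}\leq k^{10k^2}\delta^{4k}.
\]
\end{thm}
\begin{proof}
We may assume that the field is algebraically closed. Start with the closed set $G=\emptyset$, and apply Proposition \ref{step} for as long as possible. The span of the $T_i$ has dimension at most $k-1$ at the start and at least $1$ throughout. So the process stops after at most $k-2$ steps, at a closed set $G$ with
\[
|G|+1\leq\big(k^{10k}\delta^4\big)^{k-2}.
\]

Group the $T_i$ into classes of elements that are proportional over $F_G$. No minimally dependent family has three or more members. So representatives of the classes are linearly independent over $F_G$. By \eqref{identity}, the sum over each class vanishes. Since no proper subsum is zero, there is only one class. Thus $T_i/T_j\in F_G$ for all $i,j$.

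Let $f\in\cP$. Since the $T_i$ are coprime, $\ord_f(T_i/T_j)\neq0$ for some $i,j$. So $f$ is $G$-vertical, and $f\in F_G$ because $G$ is closed. The rank is therefore at most $|G|$.
\end{proof}

Some authors measure an identity by the linear span of its factors. This is bounded as well.

\begin{cor}
In a $(k,\delta)$-identity of rank $n$, the $\K$-span of $\cP$ has dimension at most $\binom{n+\delta}{\delta}$. In particular, this dimension is bounded in terms of $k$ and $\delta$.
\end{cor}
\begin{proof}
Restriction to a general affine subspace of dimension $n$ preserves the rank of the Jacobian matrix of $\cP$. By (D2), it maps the $n$-dimensional domain $\K[\cP]$ onto a domain of the same dimension, so it is injective on $\K[\cP]$. Hence it embeds the span of $\cP$ in the space of polynomials of degree at most $\delta$ in $n$ variables.
\end{proof}

\subsection{Identity testing.}

Let $\mathcal C(k,\delta,n,N)$ be the class of polynomials
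\[
\sum_{i=1}^k\prod_{j=1}^nf_{i,j},
\]
where the $f_{i,j}$ are polynomials of degree at most $\delta$ in $N$ variables. A \emph{hitting set} for this class is a set of points on which no nonzero member vanishes identically. Evaluation on a hitting set is a black-box identity test.

We use the following theorem of \cite{BMS}. Suppose that, in characteristic zero, the factors in every simple minimal identity of this shape with at most $k$ summands have transcendence degree at most $\rho$. Then a hitting set for $\mathcal C(k,\delta,n,N)$ can be constructed deterministically in time $(\delta nN\rho)^{O(\rho k\delta^2)}$.

\begin{cor}\label{pit}
Fix $k$ and $\delta$. In characteristic zero, a hitting set for $\mathcal C(k,\delta,n,N)$ can be constructed deterministically in time polynomial in $n$ and $N$.
\end{cor}
\begin{proof}
A simple identity with two summands has constant factors. For three or more summands Theorem \ref{main} applies. So we may take $\rho=k^{10k^2}\delta^{4k}$, which depends on neither $n$ nor $N$.
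\end{proof}

\begin{thebibliography}{PeSh}

\bibitem[BMS]{BMS} M. Beecken, J. Mittmann and N. Saxena, \emph{Algebraic independence and blackbox identity testing}, Inform. and Comput. 222 (2013), 2--19.

\bibitem[BrMa]{BrMa} W. D. Brownawell and D. W. Masser, \emph{Vanishing sums in function fields}, Math. Proc. Cambridge Philos. Soc. 100 (1986), 427--434.

\bibitem[DDS]{DDS} P. Dutta, P. Dwivedi and N. Saxena, \emph{Deterministic identity testing paradigms for bounded top-fanin depth-4 circuits}, Proc. Computational Complexity Conference, 2021.

\bibitem[DS]{DS} Z. Dvir and A. Shpilka, \emph{Locally decodable codes with two queries and polynomial identity testing for depth 3 circuits}, SIAM J. Comput. 36 (2007), 1404--1434.

\bibitem[Ei]{Ei} D. Eisenbud, \emph{Commutative Algebra with a View Toward Algebraic Geometry}, Springer, 1995.

\bibitem[GOS]{GOS} A. Garg, R. Oliveira and A. K. Sengupta, \emph{Rank bounds and PIT for $\Sigma^3\Pi\Sigma\Pi^d$ circuits via a new Edelstein-Kelly type theorem}, preprint, 2025.

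\bibitem[GST]{GST} M. Garrousian, A. Simis and \c S. O. Toh\u aneanu, \emph{A blowup algebra of hyperplane arrangements}, arXiv preprint, 2017.

\bibitem[GW]{GW} Z. Guo and S. Wang, \emph{Deterministic depth-4 PIT and normalization}, preprint, 2025.

\bibitem[Gu]{Gu} A. Gupta, \emph{Algebraic geometric techniques for depth-4 PIT and Sylvester-Gallai conjectures for varieties}, ECCC Report TR14-130, 2014.

\bibitem[KS]{KS} N. Kayal and S. Saraf, \emph{Blackbox polynomial identity testing for depth 3 circuits}, Proc. FOCS, 2009.

\bibitem[La]{La} J. M. Landsberg, \emph{Is a linear space contained in a submanifold? On the number of derivatives needed to tell}, J. Reine Angew. Math. 508 (1999), 53--60.

\bibitem[OSS]{OSS} C. Okonek, M. Schneider and H. Spindler, \emph{Vector Bundles on Complex Projective Spaces}, Birkh\"auser, 1980.

\bibitem[PeSh]{PeSh} S. Peleg and A. Shpilka, \emph{Polynomial time deterministic identity testing algorithm for $\Sigma^{[3]}\Pi\Sigma\Pi^{[2]}$ circuits via Edelstein-Kelly type theorem for quadratic polynomials}, Proc. STOC, 2021.

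\bibitem[PY]{PY} J. V. Pereira and S. Yuzvinsky, \emph{Completely reducible hypersurfaces in a pencil}, Adv. Math. 219 (2008), 672--688.

\bibitem[SS]{SS} N. Saxena and C. Seshadhri, \emph{From Sylvester-Gallai configurations to rank bounds: improved blackbox identity test for depth-3 circuits}, J. ACM 60 (2013), Article 33.

\end{thebibliography}

\end{document}
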